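\documentclass[a4paper,10pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\pp}{\partial}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title[]{Sharp spectral inequality and nodal set estimates
for the restricted fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study sums of eigenfunctions of the fractional Laplacian $(-\Delta)^s$, $0<s<1$, with zero exterior condition on a bounded $C^{1,1}$ domain. By a reduction to integer-order equations, we prove the Lebeau--Robbiano spectral inequality on every set of positive measure, with the optimal growth $\exp(C\La^{1/(2s)})$. Sharp interior bounds for vanishing orders and nodal sets follow.
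\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\Omega\subset\R^n$ ($n\ge1$) is a bounded connected open set such that, for some $r_0>0$,
\begin{equation}
\label{eq:ball}
\text{every point of $\Omega$ lies in an open ball of radius $r_0$ contained in $\Omega$.}
\end{equation}
All bounded $C^{1,1}$ domains have this property. Functions on $\Omega$ are extended by zero to $\R^n$. We write $\|\cdot\|$ for the norm of $L^2(\R^n)$, $\widehat u$ for the unitary Fourier transform, $|\omega|$ for the Lebesgue measure and $\cH^{n-1}$ for the Hausdorff measure. Balls in $\R^n$ and $\C^n$ are denoted by $B(x,r)$ and $\B(x,r)$, respectively. Our subject is the eigenvalue problem
\begin{align}
\label{eq:ev1}
&p(|D|)\phi(x)=\la\phi(x), & x\in\Omega,\\
\label{eq:ev2}
&\phi(x)=0, & x\in\R^n\setminus\Omega,
\end{align}
where $p(|D|)$ is the Fourier multiplier with symbol $p(|\xi|)$. The main case is
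\[
p(k)=k^{2s},\qquad p(|D|)=(-\Delta)^s,\qquad 0<s<1.
\]
More generally, we allow any continuous $p:[0,\infty)\to[0,\infty)$ for which there are $s\in(0,1]$ and $k_0,c_0\ge1$ such that
\begin{equation}
\label{eq:p}
\left\{
\begin{aligned}
&\text{$p|_{(k_0,\infty)}$ extends holomorphically to $\{|k|>k_0,\ |\arg k|<\pi\}$,}\\
&\text{and $c_0^{-1}|k|^{2s}\le|p(k)|\le c_0|k|^{2s}$ in this set.}
\end{aligned}
\right.
\end{equation}
Let $A$ be the self-adjoint operator in $L^2(\Omega)$ defined by the form $\cE(u)=\int p(|\xi|)|\widehat u|^2\,d\xi$ on the closure of $C_0^\infty(\Omega)$ in $H^s(\R^n)$. It has eigenvalues $0\le\la_1\le\la_2\le\cdots\to\infty$ and an orthonormal basis of real eigenfunctions $\phi_j$, which solve \eqref{eq:ev1}--\eqref{eq:ev2} in the sense of distributions. For $\La\ge1$ we put
\[
E_\La=\operatorname{span}\{\phi_j:\la_j\le\La\},\qquad \mu=\La^{\frac1{2s}}.
\]

For $p(k)=k^{2s}$, $A$ is called the restricted, or integral, fractional Laplacian. It describes a $2s$-stable L\'evy flight which is killed on leaving $\Omega$. Condition \eqref{eq:p} also covers the relativistic Hamiltonian $\sqrt{1-\Delta}-1$ and the mixed operators $-\rho_1\Delta+\rho_2(-\Delta)^{\beta}$ with $\rho_1,\rho_2>0$ and $0<\beta<1$.

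For the Dirichlet Laplacian in a smooth domain and a nonempty open set $\omega\subset\Omega$, one has
\begin{equation}
\label{eq:classical}
\|u\|\le e^{C\sqrt\La}\|u\|_{L^2(\omega)},\qquad u\in E_\La.
\end{equation}
This spectral inequality comes from the Carleman estimates of Lebeau and Robbiano \cite{LR}; see \cite{JL,LZ}. Jerison and Lebeau \cite{JL} also extended the nodal estimate of Donnelly and Fefferman \cite{DF} to sums of eigenfunctions. Measurable sets $\omega$ were treated in \cite{AEWZ,BM}. Spectral powers of the Dirichlet Laplacian have the same eigenfunctions, so \eqref{eq:classical} carries over to them at once \cite{Miller}.

The restricted fractional Laplacian has different eigenfunctions, and we know of no earlier proof of the corresponding inequality. Results on the associated heat equation avoid it. They use eigenvalue asymptotics when $n=1$, and the Pohozaev identity, under a geometric condition on the observed region, when $n\ge2$; see \cite{BWZ21,BWZ25}. Carleman estimates for this equation in bounded domains are listed as an open problem in \cite{BWZ25}. For a single eigenfunction, Fall and Felli \cite{FF} proved unique continuation from sets of positive measure. R\"uland \cite{Ru} obtained doubling and nodal estimates for single eigenfunctions of generalized Dirichlet-to-Neumann maps on manifolds. Spectral inequalities for pseudo-differential operators on closed manifolds are discussed in \cite{Ca}.

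Here we prove \eqref{eq:classical} for $A$, with $\mu$ in place of $\sqrt\La$, for every order $s$, every dimension and every set $\omega$ of positive measure. The growth in $\La$ is optimal. We deduce bounds of Jerison--Lebeau type for nodal sets, and stability for an inverse problem with data at a single time.

Our starting point is the device used by Kawamoto and Machida \cite{KM}, following Xu, Cheng and Yamamoto \cite{XCY}. They multiply an equation containing $\pp_t^{1/2}$ by its conjugate factor. The result is an integer-order equation, with an explicit extra term that comes from the end point $t=0$. We transfer this idea from time to space. If $p(k)=k$, an eigenfunction satisfies $(|D|-\la)\phi=g$ in $\R^n$, with $g$ supported outside $\Omega$, and the conjugate factor $|D|+\la$ gives
\[
(-\Delta-\la^2)\phi=|D|g\quad\text{in }\Omega.
\]
For general $p$ we replace the product by a Cauchy integral, in which the two conjugate values $p(\pm im)$ appear. This splits $u\in E_\La$ into a part with controlled iterated Laplacians and a superposition of solutions of $\Delta v=m^2v$. The integral is a variant of Kato's resolvent formula \cite{Kato}, and the splitting resembles Kwa\'snicki's formula for eigenfunctions on the half-line \cite{Kw}. The pieces satisfy no boundary condition, so the usual boundary Carleman estimates do not apply. Instead we continue their spherical means analytically, in the distance to a sphere, to a sector of opening larger than $\pi$. This prevents $u$ from concentrating at $\pp\Omega$.

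The spectral inequalities are stated in \S\ref{spectral} and their applications in \S\ref{appl}. The reduction and the analytic continuations are carried out in \S\ref{reduction}. The results of \S\ref{spectral} and \S\ref{appl} are then proved in \S\ref{proof}.

\section{Spectral inequalities}
\label{spectral}

Conditions \eqref{eq:ball} and \eqref{eq:p} are assumed from now on. Elements of $E_\La$ are real analytic in $\Omega$ (Theorem \ref{thm:int}), so their point values are defined. Our main result is the following.

\begin{thm}
\label{thm:main}
Let $\omega\subset\Omega$ be measurable with $|\omega|>0$. There is $C>0$, depending only on $\Omega$, $p$ and $|\omega|$, such that
\begin{equation}
\label{eq:main}
\|u\|_{L^2(\Omega)}\le\exp\bigl(C\La^{\frac1{2s}}\bigr)\|u\|_{L^2(\omega)}
\end{equation}
for all $\La\ge1$ and all $u\in E_\La$.
\end{thm}

Away from the boundary, the dependence on $\omega$ is explicit.

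\begin{thm}
\label{thm:remez}
Let $K\subset\Omega$ be compact. There is $C=C(\Omega,p,K)>0$ such that
\begin{equation}
\label{eq:remez}
\|u\|_{L^2(\Omega)}\le\left(\frac{2|\Omega|}{|\omega|}\right)^{C\mu}\|u\|_{L^2(\omega)}
\end{equation}
for all $\La\ge1$, all $u\in E_\La$ and all measurable $\omega\subset K$ with $|\omega|>0$.
\end{thm}

The next theorem shows that, apart from the value of $C$, neither estimate can be improved.

\begin{thm}
\label{thm:sharp}
Let $x_0\in\Omega$. There are $c,r_1>0$ such that, for every sufficiently large $\La$, some $u\in E_\La$ with $\|u\|=1$ satisfies
\[
\sup_{B(x_0,r)}|u|\le r^{c\mu},\qquad 0<r\le r_1.
\]
\end{thm}

\begin{rmk}
The Caffarelli--Silvestre extension \cite{CS} gives quantitative unique continuation from the pair $(u,(-\Delta)^su)$ on an open set $\omega$; see \cite{RS}. For one eigenfunction the second function is a multiple of the first. For a sum it equals $Au$, and since $A$ is nonlocal there is no local estimate of $Au|_\omega$ by $u|_\omega$. The point of \eqref{eq:main} is that only $u|_\omega$ appears.
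\end{rmk}

\section{Nodal sets and an inverse problem}
\label{appl}

\subsection{Doubling property and size of nodal sets}

The number $\mu$ is the largest frequency that one expects in $E_\La$. The following theorem gives, in the interior, the upper bound that Yau's conjecture predicts at this frequency.

\begin{thm}
\label{thm:nodal}
Let $K\subset\Omega$ be compact. There are $C,r_1>0$ such that, for all $\La\ge1$ and all real $u\in E_\La\setminus\{0\}$,
\begin{gather}
\label{eq:doubling}
\sup_{B(x,2r)}|u|\le e^{C\mu}\sup_{B(x,r)}|u|,\qquad x\in K,\ 0<r\le r_1,\\
\label{eq:nodal}
\cH^{n-1}(\{x\in K:u(x)=0\})\le C\mu.
\end{gather}
If $K$ has interior points, there is $c>0$ such that, for every large $\La$, the left-hand side of \eqref{eq:nodal} is at least $c\mu$ for some such $u$.
\end{thm}

\begin{rmk}
By \eqref{eq:doubling}, $u$ vanishes to order at most $C\mu$ at points of $K$. This is sharp by Theorem \ref{thm:sharp}. We make no claim about \eqref{eq:nodal} with $\Omega$ in place of $K$.
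\end{rmk}

\subsection{Determination of the initial value}

Let $y(t)=e^{-tA}y_0$, which is the solution of
\[
\left\{
\begin{aligned}
&\pp_ty+p(|D|)y=0, &&(x,t)\in\Omega\times(0,\infty),\\
&y=0, &&(x,t)\in(\R^n\setminus\Omega)\times(0,\infty),\\
&y(x,0)=y_0(x), &&x\in\Omega.
\end{aligned}
\right.
\]
We wish to recover $y_0$ from the values of $y$ on a set $\omega$ at one time $T$.

\begin{thm}[observation at one time]
\label{thm:ip}
Let $s>1/2$, $0<\theta<1$, and let $\omega\subset\Omega$ be measurable with $|\omega|>0$. There is $C>0$ such that, for all $T>0$ and $y_0\in L^2(\Omega)$,
\begin{equation}
\label{eq:holder}
\|y(T)\|\le C\exp\bigl(CT^{-\frac1{2s-1}}\bigr)\|y(T)\|_{L^2(\omega)}^{\theta}\|y_0\|^{1-\theta}.
\end{equation}
If $y_0\ne0$ belongs to the form domain and $\|y_0\|^2+\cE(y_0)\le1$, then
\begin{equation}
\label{eq:log}
\|y_0\|\le C_T\bigl|\log\|y(T)\|_{L^2(\omega)}\bigr|^{-1/2},
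\end{equation}
with $C_T$ independent of $y_0$. Moreover, $y(T)$ is real analytic in $\Omega$ for every $y_0\in L^2(\Omega)$.
\end{thm}

\begin{rmk}
The passage from a spectral inequality to \eqref{eq:holder} is known \cite{AEWZ,PWX}. Analyticity in $x$ was raised as an open question in \cite{BWZ19}. For related work on recovering initial values of fractional heat equations, see \cite{YL}.
\end{rmk}

\section{Reduction to integer-order equations}
\label{reduction}

A dilation of $\Omega$ preserves the eigenvalues if $p$ is dilated accordingly, and the new symbol again satisfies \eqref{eq:p}. We may therefore assume $r_0=1$. By \eqref{eq:p} we can fix $C_0\ge8k_0$, depending only on $p$, such that
\begin{equation}
\label{eq:C0}
|p(k)|\ge2\La\quad\text{for }|k|\ge C_0\mu/2,\ |\arg k|<\pi.
\end{equation}
We use a parameter $M\ge C_0\mu$ and the sets
\[
S=\Bigl\{m\in\C:|m|\ge M,\ |\arg m|\le\frac\pi6\Bigr\},\qquad
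\Sigma=\Bigl\{z\in\C:0<|z|<\frac14,\ |\arg z|<\frac{3\pi}5\Bigr\}.
\]
The letters $C,c$ denote positive constants which may change from line to line. They never depend on $\La$, $M$ or $u$. The reduction is as follows.

\begin{lem}
\label{lem:red}
Let $M\ge C_0\mu$, $u\in E_\La$ and $\|u\|=1$. Then
\begin{equation}
\label{eq:dec}
u=u^\flat+\int_M^\infty v_m\,dm\quad\text{in }L^2(\R^n),
\end{equation}
where $m\mapsto v_m\in L^2(\R^n)$ is holomorphic in a neighborhood of $S$, and
\begin{align}
\label{eq:vm}
&\Delta v_m=m^2v_m\ \text{ in }\Omega,\qquad\|v_m\|\le C\mu^s|m|^{-1-s}, && m\in S,\\
\label{eq:flat}
&\|\Delta^Nu^\flat\|_{L^2(\Omega)}\le C(2M)^{2N}, && N=0,1,2,\ldots,
\end{align}
with $C$ independent of $m$ and $N$.
\end{lem}

\begin{proof}
For $w\in E_\La$, possibly complex-valued, define $g[w]=p(|D|)w-Aw$ on $\R^n$. This distribution vanishes in $\Omega$. For $k\ge0$ we have $p(k)\le C(1+k)^{2s}$ and $k^{2s}\le C(1+p(k))$. Since $\cE(w)\le\La\|w\|^2$ and $\|Aw\|\le\La\|w\|$, it follows that
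\begin{equation}
\label{eq:energy}
\|(\mu+|\xi|)^s\widehat w\|\le C\mu^s\|w\|,\qquad
\|(\mu+|\xi|)^{-s}\widehat{g[w]}\|\le C\mu^s\|w\|.
\end{equation}

Let $0\le\la\le\La$ and $\Psi(\zeta)=(p(\sqrt\zeta)-\la)^{-1}$, with the principal square root. By \eqref{eq:p} and \eqref{eq:C0}, $\Psi$ is holomorphic in $\{|\zeta|>M^2/4\}\setminus(-\infty,0]$ and continuous up to each side of the cut, and $|\Psi(\zeta)|\le C|\zeta|^{-s}$. We apply Cauchy's formula in $\{|\zeta|>M^2\}\setminus(-\infty,0]$. On the cut we write $\zeta=-m^2$, and on the circle we expand the Cauchy kernel in a geometric series. For $|\xi|>M$ this gives
\begin{equation}
\label{eq:symbol}
\frac1{p(|\xi|)-\la}=\int_M^\infty\frac{b(m,\la)}{|\xi|^2+m^2}\,dm+\sum_{j=0}^\infty\frac{d_j(\la)}{|\xi|^{2j+2}},
\end{equation}
where
\[
b(m,\la)=\frac m{\pi i}\left(\frac1{p(-im)-\la}-\frac1{p(im)-\la}\right),\qquad
d_j(\la)=\frac1{2\pi i}\int_{|\zeta|=M^2}\zeta^j\Psi(\zeta)\,d\zeta.
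\]
The function $b(\cdot,\la)$ is holomorphic for $\re m>0$, $|m|>M/2$, and
\begin{equation}
\label{eq:bd}
|b(m,\la)|\le C|m|^{1-2s},\qquad|d_j(\la)|\le CM^{2j+2-2s}.
\end{equation}

Using the functional calculus of $A$ on the finite-dimensional space $E_\La$, we set
\[
v_m=(-\Delta+m^2)^{-1}g[b(m,A)u],\qquad g_j=g[d_j(A)u],
\]
where the inverse is taken on $\R^n$. Then $v_m$ is holomorphic in $m$, and $\Delta v_m=m^2v_m$ in $\Omega$. For $m\in S$ we have $\bigl||\xi|^2+m^2\bigr|\ge|\xi|^2+|m|^2/2$. Hence \eqref{eq:energy} and \eqref{eq:bd} give
\[
\|v_m\|\le C|m|^{s-2}\mu^s|m|^{1-2s},
\]
which proves \eqref{eq:vm}. We define $u^\flat$ by \eqref{eq:dec}, so that $\|u^\flat\|\le C$.

Write $u=\sum_l a_l\phi_l$. Multiply \eqref{eq:symbol} for $\la=\la_l$ by $a_l\widehat{g[\phi_l]}=a_l(p(|\xi|)-\la_l)\widehat{\phi_l}$ and sum over $l$. We find
\begin{equation}
\label{eq:flathat}
\widehat{u^\flat}(\xi)=\sum_{j=0}^\infty|\xi|^{-2j-2}\widehat{g_j}(\xi),\qquad|\xi|>M.
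\end{equation}
Each $g_j$ vanishes in $\Omega$. Therefore $(-\Delta)^Nu^\flat$ agrees in $\Omega$ with the inverse Fourier transform of
\[
H_N=|\xi|^{2N}\widehat{u^\flat}-\sum_{j<N}|\xi|^{2(N-j-1)}\widehat{g_j}.
\]
By \eqref{eq:energy} and \eqref{eq:bd}, $\|(\mu+|\xi|)^{-s}\widehat{g_j}\|\le CM^{2j+2-s}$. On $\{|\xi|\le2M\}$ we estimate $H_N$ from its definition. On $\{|\xi|>2M\}$, \eqref{eq:flathat} gives $H_N=\sum_{j\ge N}|\xi|^{2(N-j-1)}\widehat{g_j}$, and here $2(N-j-1)+s<0$. Together these yield
\[
\|H_N\|\le C(2M)^{2N}+C\sum_{j=0}^\infty(2M)^{2(N-j-1)}M^{2j+2}\le C(2M)^{2N}.
\]
This proves \eqref{eq:flat}.
\end{proof}

Two continuation theorems follow from Lemma \ref{lem:red}. For the second one, let $B(x_0,1)\subset\Omega$, and let $Y$ be a spherical harmonic of degree $\ell$ with $\|Y\|_{L^2(\Sp)}=1$. (If $n=1$, the sphere carries the counting measure and $\ell\in\{0,1\}$.) We put
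\[
\cT w(t)=(1-t)^{\frac{n-1}2}\int_{\Sp}w(x_0+(1-t)\sigma)Y(\sigma)\,d\sigma,\qquad0<t<1.
\]

\begin{thm}[continuation in the interior]
\label{thm:int}
Let $K\subset\Omega$ be compact. There are $C>0$ and $0<\delta<\dist(K,\pp\Omega)$ with the following property. Every $u\in E_\La$ with $\|u\|=1$ is real analytic in $\Omega$, and for each $x\in K$ it extends holomorphically to $\B(x,\delta)$ with $|u|\le e^{C\mu}$.
\end{thm}

\begin{thm}[continuation near the boundary]
\label{thm:bdry}
Let $M\ge C_0\mu$, $\ell\le M$, $u\in E_\La$ and $\|u\|=1$. Then $\cT u$ extends holomorphically from $(0,1/4)$ to $\Sigma$, and
\begin{equation}
\label{eq:bdry}
|\cT u(z)|\le C|z|^{-3}e^{CM|z|},\qquad z\in\Sigma,
\end{equation}
with $C$ independent of $x_0$ and $Y$.
\end{thm}

The proof of Theorem \ref{thm:bdry} uses an estimate for an ordinary differential equation.

\begin{lem}
\label{lem:ode}
Let $M\ge8$ and $m\in S$. Let $V$ be holomorphic in $|z|<1$, with $|V(z)|\le C_*M^2$ for $|z|\le3/4$, and let $V$ be real and at least $-4$ on $[0,3/4]$. Suppose that $h''=(m^2+V)h$ in $|z|<1$ and $\|h\|_{L^2(0,3/4)}\le1$. Then, for $|z|\le1/4$ and with $C=C(C_*)$,
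\begin{align}
\label{eq:ode1}
|h(z)|&\le CM^2e^{CM|z|} &&\text{if }|m|=M,\\
\label{eq:ode2}
|h(z)|&\le C|m|^2e^{CM|z|-\frac14\re(mz)} &&\text{if }\re(mz)\ge0.
\end{align}
\end{lem}

\begin{proof}
We have $|h''|\le C|m|^2|h|$ for $|z|\le3/4$. The Sobolev inequality therefore gives $|h|+|h'|\le C|m|^2$ on $[0,3/4]$. If $|m|=M$, Gronwall's inequality for $(h,h'/M)$ on the segment $[0,z]$ proves \eqref{eq:ode1}.

On $[0,3/4]$ we have
\[
(|h|^2)''\ge2(\re m^2+V)|h|^2\ge(|m|^2-8)|h|^2\ge\tfrac14|m|^2|h|^2.
\]
By the maximum principle, $|h(t)|^2\le C|m|^4(e^{-|m|t/2}+e^{-|m|(3/4-t)/2})$. Estimating $h'$ by $h$ and $h''$ on intervals of length $1/|m|$, we obtain
\begin{equation}
\label{eq:real}
|h(t)|+|m|^{-1}|h'(t)|\le C|m|^2e^{-|m|t/4},\qquad0\le t\le3/8.
\end{equation}

Now let $\re(mz)\ge0$ and $t=\re(mz)/\re m$. Then $0\le t\le2|z|/\sqrt3<3/8$ and $|m|t\ge\re(mz)$. The segment $[t,z]$ has length at most $3|z|$, and $m(\zeta-t)$ is purely imaginary for $\zeta$ on it. The functions
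\[
w_\pm(\zeta)=e^{\mp m(\zeta-t)}\bigl(h'(\zeta)\pm mh(\zeta)\bigr)
\]
satisfy $w_\pm'=e^{\mp m(\zeta-t)}Vh$. On the segment we thus have
\[
2|m||h|\le|w_+|+|w_-|,\qquad|w_\pm'|\le CM(|w_+|+|w_-|).
\]
Gronwall's inequality and \eqref{eq:real} give \eqref{eq:ode2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:int}]
Take $M=C_0\mu$. As in \cite{JL,Lin}, we add a variable. Define
\[
W(x,\tau)=\sum_{N=0}^\infty\frac{\tau^{2N}}{(2N)!}(-\Delta)^Nu^\flat(x)+\int_M^\infty\cos(m\tau)v_m(x)\,dm,\qquad(x,\tau)\in\Omega\times\R.
\]
By Lemma \ref{lem:red}, the series and the integral converge in $L^2(\Omega)$, locally uniformly in $\tau$. Moreover $W(\cdot,0)=u$, $\|W(\cdot,\tau)\|_{L^2(\Omega)}\le Ce^{2M|\tau|}$, and $(\Delta+\pp_\tau^2)W=0$ in the sense of distributions. Hence $W$ is harmonic. The interior estimates for harmonic functions in $\Omega\times(-1,1)$ give
\[
|\pp_x^\alpha u(x)|\le e^{C\mu}C^{|\alpha|}|\alpha|!,\qquad x\in K,
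\]
for all multi-indices $\alpha$. Summing the Taylor series proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bdry}]
We have $\|\cT w\|_{L^2(0,1)}\le\|w\|_{L^2(\Omega)}$. If $w,\Delta w\in L^2(\Omega)$, then polar coordinates give, in the sense of distributions on $(0,1)$,
\begin{equation}
\label{eq:radial}
(\cT w)''=V\cT w+\cT\Delta w,\qquad V(z)=\frac{(\ell+\frac{n-2}2)^2-\frac14}{(1-z)^2}.
\end{equation}
Since $\ell\le M$, this $V$ satisfies the hypotheses of Lemma \ref{lem:ode} with $C_*=C_*(n)$.

We first treat $u^\flat$. Put $f_j=(2M)^{-2j}\cT\Delta^ju^\flat$ for $j\ge0$. By \eqref{eq:flat} and \eqref{eq:radial},
\[
\|f_j\|_{L^2(0,1)}\le C,\qquad f_j''=Vf_j+4M^2f_{j+1}.
\]
The Sobolev inequality gives $|f_j|+|f_j'|\le CM^2$ on $[0,1/2]$, uniformly in $j$. Thus $X=(f_j,f_j'/M)_{j\ge0}$ is a bounded $\ell^\infty$-valued function which solves, componentwise, a linear system $X'=\mathcal B(z)X$. The operator $\mathcal B(z)$ on $\ell^\infty$ is holomorphic in $|z|<1/2$ and has norm at most $CM$ there. Picard iteration from $z=0$ produces a holomorphic solution in this disc, bounded by $CM^2e^{CM|z|}$. It coincides with $X$ on $[0,1/2)$ by Gronwall's inequality. Hence $\cT u^\flat$ extends to the disc, and
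\begin{equation}
\label{eq:Tflat}
|\cT u^\flat(z)|\le CM^2e^{CM|z|},\qquad|z|<1/2.
\end{equation}

Next put $h_m=\cT v_m$ for $m\in S$. By \eqref{eq:vm} and \eqref{eq:radial}, $h_m''=(m^2+V)h_m$ and $\|h_m\|_{L^2(0,1)}\le C$. So $h_m$ extends holomorphically to $|z|<1$ and obeys \eqref{eq:ode1} and \eqref{eq:ode2}. By the equation, $m\mapsto h_m$ is continuous with values in $H^2(0,3/4)$, and therefore $h_m(z)$ is jointly continuous in $(m,z)$.

Let $\Gamma$ consist of the arc of $|m|=M$ from $M$ to $Me^{-i\pi/6}$, followed by the ray $\arg m=-\pi/6$. By \eqref{eq:vm} and Cauchy's theorem, $\int_M^\infty v_m\,dm=\int_\Gamma v_m\,dm$. Hence
\begin{equation}
\label{eq:rot}
\cT u=\cT u^\flat+\int_\Gamma h_m\,dm\quad\text{in }L^2(0,1).
\end{equation}
Let $z\in\Sigma$ with $\arg z>-\pi/6$. For $m$ on the ray we have $-\pi/3<\arg(mz)<13\pi/30$, and so $\re(mz)\ge c|m||z|$. Using \eqref{eq:ode1} on the arc and \eqref{eq:ode2} on the ray, we get
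\[
\int_\Gamma|h_m(z)|\,|dm|\le Ce^{CM|z|}\Bigl(M^3+\int_0^\infty k^2e^{-ck|z|}\,dk\Bigr)\le C(M^3+|z|^{-3})e^{CM|z|}.
\]
The convergence is locally uniform, so \eqref{eq:rot} continues $\cT u$ holomorphically to $\Sigma\cap\{\arg z>-\pi/6\}$. The complex conjugate path does the same in $\Sigma\cap\{\arg z<\pi/6\}$. The two continuations agree on $(0,1/4)$ and hence define one holomorphic function in $\Sigma$. Finally, \eqref{eq:bdry} follows from the last estimate, \eqref{eq:Tflat}, and $M^3\le6|z|^{-3}e^{M|z|}$.
\end{proof}

To exploit these continuations we need three facts about holomorphic functions. The first two rest on the two-constants theorem \cite{Ra}: if $F$ is holomorphic with $|F|\le1$ in a bounded plane domain, and $|F|\le\ve\le1$ on a relatively closed segment $I$, then $|F|\le\ve^{\varpi}$, where $\varpi$ is the harmonic measure of $I$ in the domain slit along $I$.

\begin{lem}
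\label{lem:sector}
There are absolute constants $a,c>0$ with the following property. Let $N>0$ and $0<\ve\le1$. If $F$ is holomorphic in $\Sigma$, $|F(z)|\le e^{N|z|}$ in $\Sigma$, and $|F|\le\ve$ on $I=[1/16,1/4)$, then
\[
|F(t)|\le(e^{aN}\ve^c)^{t^{5/6}},\qquad0<t<1/16.
\]
\end{lem}

\begin{proof}
Let $H(z)=az^{5/6}-4z$. For $z=|z|e^{i\gamma}\in\Sigma$ we have $\cos(5\gamma/6)>0$ and
\[
\re H(z)\ge|z|\bigl(a\cos(5\gamma/6)-4\cos\gamma\bigr).
\]
Since $-4\cos(3\pi/5)>1$, we can fix $a$ so large that $\re H(z)\ge|z|$ in $\Sigma$. Then $|Fe^{-NH}|\le1$ in $\Sigma$ and $|Fe^{-NH}|\le\ve$ on $I$. Hence $|F(t)|\le e^{aNt^{5/6}}\ve^{\varpi(t)}$. The map $z\mapsto z^{5/6}$ sends $\Sigma$ onto a half-disc. Hopf's lemma at the center of this half-disc gives $\varpi(t)\ge ct^{5/6}$ for $0<t<1/16$.
\end{proof}

\begin{rmk}
It matters that the opening of $\Sigma$ exceeds $\pi$. In the right half-plane, $F(z)=(1+Nz)^{-Nz/2}$ satisfies $|F(z)|\le e^{N|z|}$, and $|F|\le e^{-cN\log N}$ on $I$ for large $N$. Nevertheless $F(1/N)=2^{-1/2}$.
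\end{rmk}

\begin{lem}
\label{lem:chain}
Let $K\subset\R^n$ be compact and connected, and let $\delta>0$. There is $\kappa=\kappa(K,\delta)>0$ with the following property. If a function $F$ on $\bigcup_{x\in K}B(x,\delta)$ extends holomorphically to each $\B(x,\delta)$, $x\in K$, with $|F|\le1$, then
\[
\sup_K|F|\le\Bigl(\sup_{B(x,\delta/8)}|F|\Bigr)^\kappa,\qquad x\in K.
\]
\end{lem}

\begin{proof}
For $x\in K$ and $\sigma\in\Sp$, apply the two-constants theorem to $z\mapsto F(x+z\sigma)$ in $|z|<\delta$, with $I=[-\delta/8,\delta/8]$. This gives $\sup_{B(x,\delta/2)}|F|\le(\sup_{B(x,\delta/8)}|F|)^c$ with an absolute $c\in(0,1)$. Any two points of $K$ are joined by a chain of points of $K$, of bounded length, with steps at most $\delta/4$. Iteration along the chain proves the lemma.
\end{proof}

The third fact is known. Part (i) is Brudnyi's inequality for plurisubharmonic functions \cite[Theorem 1.2]{Br}, applied to $N^{-1}\log|F|$. Part (ii) goes back to \cite{DF}, and we recall how it follows from (i).

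\begin{lem}
\label{lem:known}
Let $x_0\in\R^n$ and $N\ge1$. Let $F\not\equiv0$ be holomorphic in $\B(x_0,8\rho)$, with
\[
F_*:=\sup_{\B(x_0,8\rho)}|F|\le e^N\sup_{B(x_0,\rho)}|F|.
\]
Then the following hold with $C=C(n)$.

\textup{(i)} For every ball $B\subset B(x_0,\rho)$ and every measurable $\omega\subset B$ with $|\omega|>0$,
\[
\sup_B|F|\le(C|B|/|\omega|)^{CN}\sup_\omega|F|.
\]

\textup{(ii)} If $Q$ is the coordinate cube inscribed in $B(x_0,\rho)$, then $\cH^{n-1}(Q\cap\{F=0\})\le CN\rho^{n-1}$.
\end{lem}

\begin{proof}[Proof of \textup{(ii)}]
By (i), the subset of $B(x_0,\rho)$ where $|F|\le e^{-N(1+\tau)}F_*$ has measure at most $C\rho^ne^{-\tau/C}$ for $\tau>0$. Hence $\int_Q\log(F_*/|F|)\,dx\le CN\rho^n$. For $x\in Q$, Jensen's formula shows that $F$ has at most $C\log(F_*/|F(x)|)$ zeros in $Q$ on each coordinate line through $x$. The zero set is countably $(n-1)$-rectifiable. Its measure is therefore at most the sum, over the $n$ coordinate directions, of the number of zeros on a line integrated over all lines in that direction \cite[3.2.27]{Fe}. This sum is at most $CN\rho^{n-1}$.
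\end{proof}

\section{Proof of the main results}
\label{proof}

We keep the normalization $r_0=1$ and the convention on constants from \S\ref{reduction}.

\subsection{Spectral inequalities}

Let $K_0=\{x\in\Omega:\dist(x,\pp\Omega)\ge1/16\}$. The main step is a lower bound on this fixed compact set.

\begin{lem}
\label{lem:lower}
There is $C>0$ such that $\sup_{K_0}|u|\ge e^{-C\mu}$ for all $\La\ge1$ and all $u\in E_\La$ with $\|u\|=1$.
\end{lem}

\begin{proof}
Let $M\ge C_0\mu$ and suppose that
\begin{equation}
\label{eq:small}
\sup_{K_0}|u|\le\ve:=e^{-C_1M},
\end{equation}
where $C_1\ge1$ will be fixed shortly. We show that this is impossible when $M/\mu$ is large.

Let $B(x_0,1)\subset\Omega$, and let $Y$ be a normalized spherical harmonic of degree at most $M$. For $1/16\le t<1$ the sphere $|x-x_0|=1-t$ lies in $K_0$, so $|\cT u(t)|\le C\ve$. By Theorem \ref{thm:bdry}, Lemma \ref{lem:sector} applies to $F(z)=C^{-1}z^3\cT u(z)$ with $N=CM$. We fix $C_1$, independently of $\La$, $M$, $u$, $x_0$ and $Y$, so that $e^{aN}\ve^c\le e^{-M}$. Then $|\cT u(t)|\le Ct^{-3}e^{-Mt^{5/6}}$ for $0<t<1/16$. Combining the two ranges of $t$, we obtain
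\begin{equation}
\label{eq:modes}
\left|\int_{\Sp}u(x_0+r\sigma)Y(\sigma)\,d\sigma\right|\le CM^3e^{-M^{1/6}},\qquad\frac12\le r\le1-\frac1M.
\end{equation}

We now approximate $u$ by such means, using a Jackson kernel. Let $L=\lceil M/(n+1)\rceil$ and
\[
J(\cos\gamma)=J_0\left(\frac{\sin(L\gamma/2)}{L\sin(\gamma/2)}\right)^{2n+2},\qquad0\le\gamma\le\pi,
\]
where $J_0$ is chosen so that $\int_{\Sp}J(\sigma\cdot\sigma_0)\,d\sigma=1$ for $\sigma_0\in\Sp$. Then $J$ is a polynomial of degree $(n+1)(L-1)\le M$. The quotient in parentheses has modulus at most $\min\{1,\pi/(L\gamma)\}$, and it is at least $2/\pi$ for $\gamma\le1/L$. Hence $J_0\le CM^{n-1}$ and
\begin{equation}
\label{eq:J}
0\le J(\cos\gamma)\le CM^{n-1}(1+M\gamma)^{-2n-2}.
\end{equation}

Let $x\in\Omega\setminus K_0$. By \eqref{eq:ball} there is a ball $B(x_0,1)\subset\Omega$ containing $x$. Since $x\notin K_0$, we have $x=x_0+\rho\sigma_0$ with $\sigma_0\in\Sp$ and $15/16<\rho<1$. Consider the average
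\[
U=M\int_{\rho-2/M}^{\rho-1/M}\int_{\Sp}u(x_0+r\sigma)J(\sigma\cdot\sigma_0)\,d\sigma\,dr.
\]
Here $1/2\le r\le1-1/M$, because $M\ge8$. The function $\sigma\mapsto J(\sigma\cdot\sigma_0)$ is an orthogonal sum of at most $M+1$ spherical harmonics of degree at most $M$, each of norm at most $CM^{n-1}$. So \eqref{eq:modes} gives
\[
|U|\le CM^{n+3}e^{-M^{1/6}}.
\]
Write $x_0+r\sigma=x+h$ and $\sigma\cdot\sigma_0=\cos\gamma$. Then $|h|\le2/M+\gamma$ and $dh=r^{n-1}\,dr\,d\sigma$. The weight in $U$ has total mass one, so \eqref{eq:J} yields
\[
|u(x)-U|\le R(x):=C\int_{\R^n}\frac{M^n|u(x+h)-u(x)|}{(1+M|h|)^{2n+2}}\,dh.
\]
Together with \eqref{eq:small}, this shows that
\begin{equation}
\label{eq:point}
|u(x)|\le R(x)+CM^{n+3}e^{-M^{1/6}}\qquad\text{for all }x\in\Omega.
\end{equation}
This bound no longer involves the choice of the ball.

By Plancherel's theorem and \eqref{eq:energy},
\[
\|u(\cdot+h)-u\|\le2|h|^s\,\||\xi|^s\widehat u\|\le C(\mu|h|)^s.
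\]
Minkowski's inequality gives $\|R\|\le C(\mu/M)^s$. Taking the $L^2(\Omega)$ norm in \eqref{eq:point}, we arrive at
\[
1\le C(\mu/M)^s+CM^{n+3}e^{-M^{1/6}}.
\]
Since $\mu\ge1$, this is false for $M=C_2\mu$ if the constant $C_2\ge C_0$ is large enough. For this $M$, \eqref{eq:small} fails, that is, $\sup_{K_0}|u|>e^{-C_1C_2\mu}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:remez}]
Since $\Omega$ is connected, we may enlarge $K$ so that it is connected and contains $K_0$. Let $\|u\|=1$, take $\delta$ from Theorem \ref{thm:int}, and put $\rho=\delta/8$. We apply Lemma \ref{lem:chain} to $e^{-C\mu}u$ and use Lemma \ref{lem:lower}. With a larger $C$ this gives
\begin{equation}
\label{eq:two}
\sup_{B(x,\rho)}|u|\ge e^{-C\mu},\qquad\sup_{\B(x,8\rho)}|u|\le e^{C\mu},\qquad x\in K.
\end{equation}
Thus Lemma \ref{lem:known} applies to $u$ at every point of $K$, with $N=C\mu$.

Fix a finite cover of $K$ by balls $B(x,\rho)$, $x\in K$. For one of them, say $B$, we have $|\omega\cap B|\ge c|\omega|$. By Chebyshev's inequality, the set
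\[
\omega'=\bigl\{x\in\omega\cap B:|u(x)|^2\le2\|u\|_{L^2(\omega)}^2/|\omega\cap B|\bigr\}
\]
has measure at least $|\omega\cap B|/2$. Lemma \ref{lem:known} (i) for $\omega'$ and \eqref{eq:two} give
\[
e^{-C\mu}\le\sup_B|u|\le C(C/|\omega|)^{C\mu}|\omega|^{-1/2}\|u\|_{L^2(\omega)}.
\]
As $2|\Omega|/|\omega|\ge2$ and $\mu\ge1$, this implies \eqref{eq:remez}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a compact set $K\subset\Omega$, depending only on $\Omega$ and $|\omega|$, with $|\Omega\setminus K|\le|\omega|/2$. Then $|\omega\cap K|\ge|\omega|/2$, and Theorem \ref{thm:remez} for $\omega\cap K$ gives \eqref{eq:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
We use the standard dimension count. Fix a cube $Q\Subset\Omega$. Let $w\in H_0^1(Q)$ be a combination of the Dirichlet eigenfunctions of $-\Delta$ in $Q$ with eigenvalues at most $(\eta\mu)^2$. By H\"older's inequality on the Fourier side,
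\[
\cE(w)\le C(1+(\eta\mu)^{2s})\|w\|^2\le\La\|w\|^2,
\]
if $\eta>0$ is small and fixed and $\La$ is large. The min-max principle gives $\dim E_\La\ge c\mu^n$.

There are at most $N^n$ multi-indices with $|\alpha|<N$. Hence there are $c_1>0$, an integer $N\ge c_1\mu$, and $u\in E_\La$ with $\|u\|=1$ such that $\pp_x^\alpha u(x_0)=0$ for $|\alpha|<N$. Theorem \ref{thm:int} and the Schwarz lemma on complex lines through $x_0$ give
\[
\sup_{B(x_0,r)}|u|\le e^{C\mu}(r/\delta)^{c_1\mu},\qquad0<r<\delta.
\]
The right-hand side is at most $r^{c_1\mu/2}$ for $r\le r_1$, with $r_1$ independent of $\La$.
\end{proof}

\subsection{Nodal sets and stability for the initial value}

\begin{proof}[Proof of Theorem \ref{thm:nodal}]
Let $\|u\|=1$. By \eqref{eq:two}, Lemma \ref{lem:known} applies at each $x\in K$ with $N=C\mu$. Part (i), with $B=B(x,2r)$ and $\omega=B(x,r)$, gives \eqref{eq:doubling} for $r\le\rho/2$. Part (ii) and a finite cover of $K$ give \eqref{eq:nodal}.

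For the last assertion, take a closed coordinate cube $Q\subset K$ and a real $\chi\in C_0^\infty(\Omega)$ with $\chi=1$ on $Q$. Let $w=\chi\sin(\eta\mu x_1)$ with $\eta\mu\ge1$, and let $u$ be the orthogonal projection of $w$ onto $E_\La$. Then
\[
\|u-w\|^2\le\La^{-1}\cE(w)\le C\eta^{2s}.
\]
Cut each segment of $Q$ parallel to the $x_1$-axis into full periods of length $P=2\pi/(\eta\mu)$, discarding the remainder. If $u$ has no zero on a period, it has a fixed sign there, and the integral of $|u-w|^2$ over that period is at least $P/4$. Integrated over $(x_2,\ldots,x_n)$, the number of such periods is thus at most $C\eta^{2s}/P$. The integrated number of all periods is at least $|Q|/(2P)$ for large $\La$.

Fix $\eta$ small. Then $u\ne0$, and the integrated number of periods containing a zero is at least $|Q|/(4P)$. Projection along the $x_1$-axis does not increase $\cH^{n-1}$. Applying this in each slab of width $P$, we get $\cH^{n-1}(Q\cap\{u=0\})\ge|Q|/(4P)\ge c\mu$.
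\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ip}]
Put $\ve=\|y(T)\|_{L^2(\omega)}$, so that $\ve\le\|y_0\|$. For $\La\ge0$, the part of $y(T)$ with eigenvalues above $\La$ has norm at most $e^{-\La T}\|y_0\|$. Theorem \ref{thm:main}, applied to the remaining part, gives
\[
\|y(T)\|\le C\exp\bigl(C\La^{\frac1{2s}}\bigr)\bigl(\ve+e^{-\La T}\|y_0\|\bigr).
\]
Since $2s>1$, Young's inequality gives $C\La^{1/(2s)}\le(1-\theta)\La T+C'T^{-1/(2s-1)}$. If $\ve>0$, we choose $\La$ with $e^{\La T}=\|y_0\|/\ve$. If $\ve=0$, we let $\La\to\infty$. In both cases \eqref{eq:holder} follows.

Next let $y_0$ be as in \eqref{eq:log}. Jensen's inequality in the eigenfunction expansion gives
\[
\|y(T)\|\ge\|y_0\|\exp\bigl(-T\cE(y_0)/\|y_0\|^2\bigr)\ge\|y_0\|\exp(-T\|y_0\|^{-2}).
\]
We combine this with \eqref{eq:holder} for $\theta=1/2$. Since $\|y_0\|\le1$, we get
\[
\ve^{-1}\le C_T\|y_0\|^{-1}\exp(2T\|y_0\|^{-2})\le\exp(C_T'\|y_0\|^{-2}),
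\]
which is \eqref{eq:log}.

Finally, write $y(T)=\sum_{j\ge1}u_j$, where $u_j$ is the part with eigenvalues in $[(j-1)^{2s},j^{2s})$. By Theorem \ref{thm:int}, each $x\in\Omega$ has a complex neighborhood, independent of $j$, on which $u_j$ is holomorphic and
\[
|u_j|\le e^{Cj-T(j-1)^{2s}}\|y_0\|.
\]
The series converges uniformly there because $2s>1$. Hence $y(T)$ is real analytic in $\Omega$.
\end{proof}

\end{document}
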